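# On the covering gonality of varieties defined by equations of low degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^N$ be an irreducible component of an intersection of hypersurfaces of degree $t$, with arbitrary singularities. Assume that the canonical class of a resolution dominates $r$ times the hyperplane class. We prove that the covering gonality of $X$ is at least $t^{(r+1)/(t-1)}$. For quadrics, this is optimal in every dimension.

We deduce that, for any fixed even level, the covering gonality and the degree of irrationality of the moduli space of principally polarized abelian $g$-folds grow at least exponentially with $g$.

## 1. Introduction

Let $X$ be a complex projective variety of positive dimension. Its *covering gonality* $\operatorname{cov.gon}(X)$ is the least gonality of the normalization of a curve through a very general point of $X$. It bounds from below the *degree of irrationality* $\operatorname{irr}(X)$, which is the least degree of a dominant rational map $X\dashrightarrow\mathbb P^{\dim X}$. Little is known about these invariants for moduli spaces.

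**Problem 1.1** (Donagi, cf. [BDELU, Problem 4.4]). *Bound the measures of irrationality of the moduli spaces of curves and of principally polarized abelian varieties.*

The standard source of lower bounds is the canonical bundle. Let $X\subset\mathbb P^N$, let $\widetilde X\to X$ be a resolution, and write $H$ for the hyperplane class and its pull-backs. If $K_{\widetilde X}-rH$ is effective, then $\operatorname{cov.gon}(X)\ge r+2$ by [BDELU]. Plane curves show that nothing more is true in general. Our point is that the bound becomes exponential in $r$ once the degree of the equations of $X$ is fixed.

**Model Theorem.** *Let $X$ be an irreducible component of an intersection of quadrics. If $K_{\widetilde X}-rH$ is effective for an integer $r\geq0$, then $\operatorname{cov.gon}(X)\ge 2^{r+1}$.*

**Example 1.2.** Let $C\subset\mathbb P^{r+3}$ be the intersection of $r+2$ general diagonal quadrics. Then $K_C=rH$, and the first three coordinates map $C$ onto a conic with degree $2^{r+1}$. The Segre image of $C^n$ is cut out by quadrics, has canonical class $rH$, and is covered by copies of $C$. So the Model Theorem is sharp for every $r$ and in every dimension.

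### 1.1. Main results

• **Varieties defined in low degree**

**Theorem A.** *Let $X\subset \mathbb P^N$ be a positive dimensional irreducible component of the common zero set of a family of forms of degree $t\ge2$.*

1. *If $H^0(\widetilde X,K_{\widetilde X}-rH)\ne0$ for an integer $r\ge0$, then $\operatorname{cov.gon}(X)\ge t^{\frac{r+1}{t-1}}$.*
2. *If $K_{\widetilde X}-rH$ is pseudoeffective for a real number $r>0$, then $\operatorname{cov.gon}(X)\ge t^{\frac{r}{2(t-1)}}$.*

The hypothesis on the equations is only set-theoretic. The bounds involve neither $N$, nor $\dim X$, nor the number of equations.

• **Siegel modular varieties**

Let $\mathcal A_g(\ell)$ and $\mathcal A_g(\ell,2\ell)$ be the quotients of the Siegel space $\mathbb H_g$ by the principal congruence subgroup $\Gamma(\ell)$ and by Igusa's group $\Gamma(\ell,2\ell)$.

**Theorem B.** *For every $g\ge 9$ and every even $\ell\ge2$, one has*
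$$\operatorname{irr}\mathcal A_g(\ell)\ \ge\ \operatorname{cov.gon}\mathcal A_g(\ell)\ \ge\ 2^{(g-8)/960}.$$
*Moreover, $\operatorname{cov.gon}\mathcal A_g(8,16)\ge 4^{(g-8)/3}$.*

This gives an exponential lower bound in Problem 1.1 for abelian varieties with a level two structure. We obtain no bound for $\mathcal A_g$ without level structure or for $\mathcal M_g$, and we do not claim that the order of growth in Theorem B is optimal.

• **A Cayley–Bacharach inequality**

For a subvariety $V\subset\mathbb P^N$ of dimension $v\geq1$ with resolution $\widetilde V$, set
$$\sigma(V)=\frac{K_{\widetilde V}\cdot H^{v-1}}{H^v}.$$
This number does not depend on the resolution. Both theorems above come from the following one.

**Theorem C.** *Let $k\subset\mathbb C$ be a subfield and let $Z\subset\mathbb P^N(\overline k)$ be one Galois orbit. Let $B\supset Z$ be the common zero set of a family of forms of degree $t\ge2$ with coefficients in $k$. Let $j\ge0$ be an integer, and assume that*

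1. *$Z$ does not impose independent conditions on the forms of degree $j$;*
2. *$\sigma(V)\ge j$ for every positive dimensional irreducible subvariety $V\subset B$ meeting $Z$.*

*Then $|Z|\ge t^{\frac{j+1}{t-1}}$.*

### 1.2. Further comparison to previous results

• Multiplicative bounds were first found for complete intersections: by Lazarsfeld [Laz97] for smooth curves, and by Chen, Church and Zhao [CCZ] for general complete intersections of large degrees. We refer to [CM] for a survey. These results do not apply to the models in Theorem B, which are special, singular, and of codimension exponential in $g$.

• Brunebarbe [Bru] proved that the gonality of curves in $\mathcal A_g(p)$ tends to infinity with the level $p$, for fixed $g$. In Theorem B the level is fixed and $g$ grows. For $\mathcal M_g$, a linear lower bound on the covering genus was recently obtained in [CG].

• When $B$ is finite and $t=2$, the number $2^{j+1}$ in Theorem C is the one predicted by Eisenbud, Green and Harris [EGH]. For our purposes it is essential to allow $B$ to have positive dimension.

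• The ingredients of the proof are classical. We use initial exponents as in [LM], and compare them with log canonical thresholds as in [dFEM]. We differentiate sections as in [EKL], and keep track of the remaining log discrepancy as in [Hel]. The use of singular hypersurfaces to separate finite sets goes back to [EV].

### 1.3. Outline of the proof

A general fibre $Z$ of a pencil on a covering curve satisfies the hypotheses of Theorem C. To prove that theorem, we introduce a convex function $F$ on $\mathbb R_{\ge0}^N$. It measures by how much the degree of a polynomial must exceed its multiplicity along $Z$ when its initial exponent is prescribed.

If $F(x)$ is small for some $x$ close to $(1,\dots,1)$, we get a divisor of degree little more than $N$ which is klt along $Z$ and has multiplicity almost $N$ there. Adding a small multiple of the equations of $B$ creates a log canonical centre inside $B$. Nadel vanishing prevents this centre from being a point, and subadjunction prevents it from having positive dimension.

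Hence $F$ is large near $(1,\dots,1)$. A supporting hyperplane and a count of monomials then show that $|Z|$ is exponentially large.

### 1.4. Organization of the paper

• §2. We study the function $F$.

• §3. We prove Theorem C.

• §4. We deduce Theorem A.

• §5. We show that equations of bounded degree descend along abelian covers of bounded exponent, and we prove Theorem B.

## 2. A convex function attached to a closed point

### 2.1. Initial exponents

Let $k\subset \mathbb C$ be a subfield, let $p\in\overline k^N$, and let $d=[k(p):k]$ be the cardinality of its Galois orbit. For $x\in\mathbb R^N$ we write $|x|=\sum_i|x_i|$. The notation $x\le y$ refers to the coordinatewise order, and $\epsilon_1,\dots,\epsilon_N$ is the standard basis.

A non-zero polynomial $s\in k[z_1,\dots,z_N]$ has an expansion
$$s=\sum_\alpha a_\alpha(z-p)^\alpha,\qquad a_\alpha\in k(p).$$
Let $\nu(s)\in\mathbb N^N$ be the least $\alpha$ with $a_\alpha\ne0$ for the graded lexicographic order. Then $\nu(ss')=\nu(s)+\nu(s')$ and $|\nu(s)|=\operatorname{mult}_ps$.

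The minimal polynomial of $p_i$, in the variable $z_i$, has initial exponent $\epsilon_i$. So $\nu$ is surjective, and we can define
$$f(\alpha)=\min\{\deg s\;:\;\nu(s)=\alpha\}-|\alpha|\ \ge0 .$$

**Lemma 2.1.** *There is a continuous function $F:\mathbb R^N_{\ge0}\to\mathbb R_{\ge0}$ which is positively homogeneous, subadditive and non-decreasing, and such that*
$$F(\alpha)=\lim_{m\to\infty}\frac{f(m\alpha)}m\le f(\alpha)\qquad(\alpha\in\mathbb N^N).$$

*Proof.* Taking products shows that $f$ is subadditive. If $\nu(s)=\alpha$ and $\alpha_i>0$, then $\partial s/\partial z_i$ has coefficients in $k$, initial exponent $\alpha-\epsilon_i$, and degree at most $\deg s-1$. Hence $f$ is non-decreasing.

By Fekete's lemma, the limit exists and is at most $f(\alpha)$. It extends by homogeneity to a subadditive, non-decreasing function $F$ on $\mathbb Q^N_{\ge0}$. With $M=\max_if(\epsilon_i)$, we have
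$$F(x)\le F\big(y+(x-y)^+\big)\le F(y)+M|x-y|.$$
So $F$ is Lipschitz and extends to $\mathbb R^N_{\ge0}$. ∎

### 2.2. The counting inequality

**Proposition 2.2.** *Let $\tau>0$ and $\rho\ge0$. Assume that*
$$F(x)+\tau\,(N-|x|)\ge\rho\qquad\text{for all }x\in[0,1]^N. \tag{2.1}$$
*Then $d\ge(1+\tau)^{\rho/\tau}$.*

*Proof.* **Step 1. A linear minorant of $F$.** For $y\in\mathbb R^N_{\ge0}$, set
$$\Phi(y)=\min_{0\le x\le y}\big(F(x)+\tau|y-x|\big).$$
This function is positively homogeneous and subadditive, hence convex. It satisfies $\Phi\le F$ and $\Phi(\epsilon_i)\le\tau$. By (2.1), we also have $\Phi(1,\dots,1)\ge\rho$.

Let $b$ be a subgradient of $\Phi$ at the interior point $(1,\dots,1)$. By homogeneity, $\langle b,y\rangle\le\Phi(y)$ for all $y\ge0$, with equality at that point. Thus $b_i\le\tau$ and $\sum b_i\ge\rho$.

Put $c_i=\max(b_i,0)$. Given $y\ge0$, let $y'$ be obtained from $y$ by setting to zero the coordinates with $b_i<0$. Since $F$ is non-decreasing,
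$$\langle c,y\rangle=\langle b,y'\rangle\le F(y')\le F(y).$$
We have found $c$ such that
$$0\le c_i\le\tau,\qquad\sum_ic_i\ge\rho,\qquad\langle c,\cdot\rangle\le F. \tag{2.2}$$

**Step 2. Counting monomials.** Filter the $k$-vector space of polynomials of degree at most $m$ by the value of $\nu$. The initial coefficient embeds each graded piece in $k(p)$, so each piece has dimension at most $d$. If the piece of index $\alpha$ is non-zero, then
$$m\ge|\alpha|+f(\alpha)\ge\sum_i(1+c_i)\alpha_i.$$
Therefore
$$\binom{N+m}{N}\le d\cdot\#\Big\{\alpha\in\mathbb N^N:\sum_i(1+c_i)\alpha_i\le m\Big\}.$$
Dividing by $m^N/N!$ and letting $m\to\infty$ gives $d\ge\prod_i(1+c_i)$.

By concavity of the logarithm, $1+c\ge(1+\tau)^{c/\tau}$ for $c\in[0,\tau]$. The result now follows from (2.2). ∎

## 3. A Cayley–Bacharach inequality

### 3.1. Log canonical centres in projective space

Let $\Delta$ be an effective $\mathbb Q$-divisor of degree $\kappa$ on $\mathbb P^N$. By an *lc centre* of $\Delta$ we mean the centre $V$ of a divisor of log discrepancy zero, the pair $(\mathbb P^N,\Delta)$ being log canonical at the generic point of $V$.

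**Lemma 3.1.** *Let $Z$ be a finite set, each point of which is an lc centre of $\Delta$. Then $Z$ imposes independent conditions on the forms of degree $j$, for every integer $j>\kappa-N-1$.*

*Proof.* For $y\in Z$, choose a divisor $E_y$ with centre $y$ such that $\operatorname{ord}_{E_y}\Delta=A_y$, where $A_y$ is the log discrepancy of $E_y$ over $\mathbb P^N$. Let $A=\max A_y$. For a small rational $\varepsilon>0$, consider the multiplier ideal
$$\mathcal J=\mathcal J\big((1-\varepsilon)\Delta;\ \mathcal I_Z^{A\varepsilon}\big).$$

The pair $(\mathbb P^N,(1-\varepsilon)\Delta)$ is klt near $Z$, so $\mathcal J$ is trivial on a punctured neighbourhood of $Z$. On the other hand, the new log discrepancy of $E_y$ is at most $\varepsilon A_y-A\varepsilon\le0$. So the points of $Z$ are isolated points of the zero scheme of $\mathcal J$.

Choose $a$ such that $\mathcal I_Z(a)$ is globally generated. For $\varepsilon$ small we have $j>(1-\varepsilon)\kappa+aA\varepsilon-N-1$. Nadel's vanishing theorem [Laz04, §9.4] then gives $H^1(\mathbb P^N,\mathcal J(j))=0$, and the lemma follows. ∎

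**Lemma 3.2.** *If $V$ is a positive dimensional lc centre of $\Delta$, then $\sigma(V)\le\kappa-N-1$.*

*Proof.* Let $\varepsilon>0$. We apply tie-breaking at the generic point of $V$ (cf. [Kol, §8.7]). It gives an effective $\mathbb Q$-divisor $\Delta'$ of degree at most $\kappa+\varepsilon$ which is log canonical at that point and has a unique divisor of log discrepancy zero with centre $V$.

In this situation, Kawamata's subadjunction theorem [Kaw], in the form of [HMX, Theorem 4.2], says that
$$(K_{\mathbb P^N}+\Delta')|_{V^\nu}-K_{V^\nu}$$
is pseudoeffective on the normalization $V^\nu$. Intersect with $H^{\dim V-1}$ and let $\varepsilon\to0$. ∎

### 3.2. Proof of Theorem C

Choose an affine chart defined over $k$ and containing $Z$. Pick $p\in Z$, and use the notation of §2, so that $d=|Z|$. Let $\mathfrak a$ be the ideal sheaf generated by the given forms of degree $t$. It is non-zero by hypothesis (2), since $\sigma(\mathbb P^N)<0$.

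By Proposition 2.2 and the continuity of $F$, it suffices to prove that
$$F(x)+(t-1)(N-|x|)\ge j+1 \tag{3.1}$$
for every rational $x\in[0,1)^N$. Fix such an $x$, and an integer $m>0$ with $mx\in\mathbb N^N$.

**Step 1. A klt divisor.** Choose $s\in k[z]$ with $\nu(s)=mx$ and $\deg s=m|x|+f(mx)$. Let $D$ be $\frac1m$ times the closure in $\mathbb P^N$ of the divisor of $s$. Then
$$\deg D=|x|+\frac{f(mx)}m,\qquad\operatorname{mult}_pD=|x|.$$

There are positive integer weights on the variables $z_i-p_i$ for which $(z-p)^{mx}$ is the unique monomial of lowest weight in $s$. The corresponding $\mathbb C^*$-action degenerates $s$ to a multiple of this monomial. All exponents of the monomial are less than $m$. By semicontinuity of log canonical thresholds [DK], the pair $(\mathbb P^N,D)$ is therefore klt at $p$.

**Step 2. A centre inside $B$.** Let $c$ be the log canonical threshold of $\mathfrak a$ with respect to $(\mathbb P^N,D)$ at $p$. It is a positive rational number. Since $\mathfrak a$ vanishes at $p$, blowing up $p$ shows that
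$$c\le N-|x|.$$

The triple $(\mathbb P^N,D,\mathfrak a^c)$ is log canonical at $p$, and some divisor $E$ of log discrepancy zero has a centre $V$ containing $p$. As $(\mathbb P^N,D)$ is klt at $p$, we must have $\operatorname{ord}_E\mathfrak a>0$. Hence $V\subset B$.

Let $G_1,\dots,G_q$, with $q>c$, be general members of the linear system spanned by the given forms, and set
$$\Delta=D+\frac cq\sum_iG_i.$$
By Bertini's theorem on a log resolution, $\Delta$ has the same lc centres as the triple. Its degree is $\kappa=\deg D+tc$.

**Step 3. Conclusion.** We claim that $j\le\kappa-N-1$.

If $\dim V>0$, this follows from hypothesis (2) and Lemma 3.2.

If $V=\{p\}$, then every point of $Z$ is an lc centre, because $D$ and $\mathfrak a$ are defined over $k$. The claim then follows from hypothesis (1) and Lemma 3.1.

In both cases we obtain
$$j+N+1\le\kappa\le|x|+\frac{f(mx)}m+t\,(N-|x|).$$
Letting $m\to\infty$ gives (3.1). ∎

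## 4. A criterion for large covering gonality

Let $X$ be as in Theorem A. Fix a countable algebraically closed field $k_0\subset\mathbb C$ over which the equations, $X$ and $\widetilde X$ are defined. Let $\Sigma\subset X$ be the union of the proper subvarieties defined over $k_0$. It is a countable union. It contains the intersection of $X$ with the other components of the zero set $B$ of the equations.

### 4.1. Subvarieties through a very general point

The following fact is standard.

**Lemma 4.1.** *Let $V\subset X$ be an irreducible subvariety of positive dimension, not contained in $\Sigma$. Then $\sigma(V)\ge r$. In case (1) of Theorem A, one even has $H^0(\widetilde V,K_{\widetilde V}-rH)\ne0$.*

*Proof.* Take the $k_0$-closure of the point $[V]$ in the Hilbert scheme. This exhibits $V$ as a geometric generic member of a family defined over $k_0$. The family dominates $X$, because $V\not\subset\Sigma$.

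After resolving the total space and shrinking the base, we get a smooth projective family $\mathcal V\to S$ with fibre $\widetilde V$, together with a dominant morphism $\mathcal V\to\widetilde X$. This morphism is submersive at a general point of $\widetilde V$. Let $u:\widetilde V\to\widetilde X$ be its restriction.

The normal sheaf of $u$ is then generically generated by global sections. Its first Chern class $K_{\widetilde V}-u^*K_{\widetilde X}$ is therefore linearly equivalent to an effective divisor.

In case (1), the system $|K_{\widetilde X}-rH|$ has a member defined over $k_0$. This member does not contain $u(\widetilde V)$, so $K_{\widetilde V}-rH$ is effective.

In case (2), the class $K_{\widetilde X}-r'H$ is big for every rational $r'<r$. The same argument, applied to a multiple of this class, gives $\sigma(V)\ge r'$. ∎

### 4.2. Proof of Theorem A

Put $j=r$ in case (1), and $j=\lceil r/2\rceil-1$ in case (2). We must show that $\operatorname{cov.gon}(X)\ge t^{(j+1)/(t-1)}$.

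Let $C$ be the normalization of a curve in $X$ which is not contained in $\Sigma$. Let $\varphi:C\to\mathbb P^1$ be a morphism of degree $d\geq1$.

**Step 1. A twisted differential.** There is a non-zero section $\omega\in H^0(C,K_C-jH)$.

In case (1) this is Lemma 4.1. In case (2), let $h$ be the genus of $C$ and $\delta=H\cdot C$. The lemma gives $2h-2\ge r\delta>2j\delta$. Hence $\deg(K_C-jH)\ge h$, and Riemann–Roch provides $\omega$.

**Step 2. The generic fibre of $\varphi$.** Let $k_1\supset k_0$ be a countable algebraically closed subfield of $\mathbb C$ over which $C\to X$, $\varphi$ and $\omega$ are defined. Pick $y\in\mathbb C\setminus k_1$, and set
$$k=k_1(y),\qquad Z=\varphi^{-1}(y).$$

The set $Z$ is one Galois orbit over $k$, and it contains no point of $C(k_1)$. In particular it consists of $d$ distinct points, it maps injectively into $X\setminus\Sigma$, and $\omega$ vanishes nowhere on it.

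For any form $P$ of degree $j$, the product $P\omega$ is a holomorphic $1$-form on $C$, so its trace to $\mathbb P^1$ is zero. Evaluating at $y$ gives a linear relation, with non-zero coefficients, among the values of $P$ on $Z$. This is hypothesis (1) of Theorem C.

An irreducible subvariety of $B$ meeting $Z$ lies in $X$ and not in $\Sigma$. So hypothesis (2) follows from Lemma 4.1. Theorem C now gives $d\ge t^{(j+1)/(t-1)}$. ∎

**Example 4.2.** Let $C$ be a possibly singular curve of degree $\delta$ and geometric genus $h\geq2$. If $C$ is an irreducible component of an intersection of quadrics, Theorem A (2) reads
$$h\le1+\delta\log_2\operatorname{gon}(C).$$

## 5. Applications to Siegel modular varieties

### 5.1. Descent of equations along abelian covers

Let $K$ be a function field over $\mathbb C$. Let $W\subset K$ be a finite dimensional subspace which contains $1$ and generates $K$. A spanning family $1,x_1,\dots,x_N$ of $W$ defines a model $X_W\subset\mathbb P^N$ of $K$.

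We say that $W$ is *defined in degree $t$* if $X_W$ is an irreducible component of the zero set of a family of forms of degree $t$. This does not depend on the spanning family. It can be checked in the affine chart, with polynomials of degree at most $t$.

We write $W^m$ for the span of the products of $m$ elements of $W$.

**Lemma 5.1.** *Let $G$ be a finite abelian group of exponent dividing $e$, acting on $K$ and preserving $W$. Assume that $W$ is defined in degree $t$, and that $W'=(W^{et})^G$ generates $K^G$. Then $W'$ is defined in degree $et$.*

*Proof.* Take a basis $1,x_1,\dots,x_N$ of $W$ consisting of eigenvectors. Then $W'$ is spanned by the invariant monomials $x^w$ with $|w|\le et$. Let $v_w$ be the corresponding affine coordinates, with $v_0=1$. Among them are the coordinates $u_i$ corresponding to $x_i^e$.

The space of equations of $X_W$ of degree at most $t$ has a basis of eigenvectors $R$. If $M$ is a monomial occurring in $R$, then $RM^{e-1}$ is invariant and has degree at most $et$. So it can be written as an affine linear function $L_R(v)$.

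The variety $X_{W'}$ therefore satisfies the following equations, all of degree at most $et$:
$$v_w^e=\prod_iu_i^{w_i},\qquad L_R(v)=0. \tag{5.1}$$

Let $a\in X_W$ be a general point, and let $b\in X_{W'}$ be its image. All coordinates of $a$ are non-zero, and the equations $R$ define $X_W$ near $a$.

Let $v$ be a solution of (5.1) close to $b$ in the Euclidean topology. Let $z_i$ be the $e$-th root of $u_i$ which is close to $a_i$. Each ratio $v_w/z^w$ is an $e$-th root of unity close to $1$, so $v_w=z^w$. The equations $L_R(v)=0$ then give $R(z)=0$. Hence $z\in X_W$, and so $v\in X_{W'}$.

Thus (5.1) defines $X_{W'}$ near $b$, which proves the lemma. ∎

### 5.2. Theta constants

Assume from now on that $g\geq9$. Put $\mathbf e(z)=e^{2\pi iz}$ and $\tau[v]={}^tv\tau v$. We use two families of theta constants:
$$\Theta_a(\tau)=\sum_{v\in a+8\mathbb Z^g}\mathbf e\big(\tau[v]/16\big),\qquad a\in(\mathbb Z/8)^g,$$
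$$\theta_m(\tau)=\sum_{w\in m'+\mathbb Z^g}\mathbf e\big(\tau[w]/2+w\cdot m''\big),\qquad m=(m',m'')\in\{0,\tfrac12\}^{2g}\text{ even}.$$

We rely on the following classical results.

**(T1)** [Mum67, §6], [Mum91, §10]. The $\Theta_a$ embed $\mathcal A_g(8,16)$ in $\mathbb P^{8^g-1}$. The image is an open subset of the locus defined by Riemann's quartic relations and by $\Theta_a=\Theta_{-a}$.

**(T2)** [Igu, Ch. V]. The $\theta_m$ embed $\mathcal A_g(4,8)$ in projective space, and the Satake compactification is the normalization of the closure of the image. The $\theta_m$ are pairwise non-proportional.

**(T3)** The theta transformation law [Igu, Ch. V]. The quartic monomials in the $\Theta_a$ span a space $U$ which is stable under the weight two action of $\mathrm{Sp}_{2g}(\mathbb Z)$. This group permutes the $\theta_m$, up to roots of unity and a common automorphy factor, and the kernel of the permutation action is $\Gamma(2)$. Each $\theta_m^4$ is a modular form of weight two for $\Gamma(2)$.

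Write $K(\Gamma)$ for the function field of $\Gamma\backslash\mathbb H_g$. The next statement is classical; we include a proof.

**Lemma 5.2.** *The functions $\theta_m^4/\theta_0^4$ generate $K(\Gamma(2))$.*

*Proof.* By (T2), the field $K(\Gamma(4,8))$ is a Kummer extension of the field that these functions generate. Let $\gamma$ be an element of the Galois group. We must show that it comes from $\Gamma(2)$.

It multiplies each $\theta_m/\theta_0$ by a root of unity. By (T2), it is therefore an automorphism of the Satake compactification. It restricts to an isomorphism between two open subsets of $\mathcal A_g(4,8)$ whose complements have codimension at least two.

The preimages of these open sets in $\mathbb H_g$ are simply connected, and $\mathbb H_g$ is biholomorphic to a bounded convex domain. So $\gamma$ and its inverse lift to these preimages, and extend to $\mathbb H_g$ by Hartogs' theorem. Thus $\gamma$ comes from the normalizer of $\pm\Gamma(4,8)$ in $\mathrm{Sp}_{2g}(\mathbb R)$. This normalizer is discrete and contains the maximal discrete subgroup $\mathrm{Sp}_{2g}(\mathbb Z)$, so it equals $\mathrm{Sp}_{2g}(\mathbb Z)$.

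By (T3), we get $\theta_{\gamma m}=c_m\psi\,\theta_m$ for constants $c_m$ and a single meromorphic function $\psi$. Taking the product over $m$ shows that $\psi$ is constant. Hence $\gamma m=m$ for all $m$, and $\gamma\in\Gamma(2)$. ∎

**Proposition 5.3.** *The field $K(\Gamma(2))$ is generated by a subspace $W_2\ni1$ which is defined in degree $16$, and such that $\theta_0^{256}W_2$ consists of modular forms of weight $128$.*

*Proof.* **Step 1. Level $(8,16)$.** In the double series for $\theta_m\theta_0$, with summation variables $w$ and $w'$, substitute $v=2(w+w')$ and $v'=2(w-w')$. These are integral vectors, and the quadratic term becomes $(\tau[v]+\tau[v'])/16$. The range of summation and the phase depend only on $v$ and $v'$ modulo $8$. Hence $\theta_m\theta_0$ is a quadratic form in the $\Theta_a$.

It follows that $W_0=\theta_0^{-4}U$ contains $1$ and all the $\theta_m/\theta_0$. It is stable under $\Gamma(2)$, by (T3).

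By (T1), the space $W_0$ generates $K(\Gamma(8,16))$. It is defined in degree $2$, since the fourth Veronese variety is cut out by quadrics and quartic equations become linear on it.

**Step 2. Level $(4,8)$.** The square of an element of $\Gamma(4,8)$ lies in $\Gamma(8,16)$. So the quotient of these two groups is abelian of exponent two.

The space $W_1=(W_0^4)^{\Gamma(4,8)}$ contains the $\theta_m/\theta_0$, hence generates $K(\Gamma(4,8))$. By Lemma 5.1, it is defined in degree $4$. It is stable under $\Gamma(2)$, because $\Gamma(4,8)$ is a normal subgroup.

**Step 3. Level $2$.** The group $\Gamma(2)$ multiplies the generators $\theta_m/\theta_0$ of $K(\Gamma(4,8))$ by fourth roots of unity. So it acts on this field through an abelian group of exponent dividing four.

The space $W_2=(W_1^{16})^{\Gamma(2)}$ generates $K(\Gamma(2))$, by Lemma 5.2. It is defined in degree $16$, by Lemma 5.1. Finally, $\theta_0^{256}W_2$ lies in the span of the products of $64$ elements of $U$, which gives the assertion on weights. ∎

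### 5.3. Proof of Theorem B

Let $\lambda$ be the ample $\mathbb Q$-line bundle of modular forms of weight one on the Satake compactification of $\mathcal A_g$. We use the same letter for its pull-backs.

**Lemma 5.4.** *Let $Y$ be a smooth projective variety with a generically finite morphism onto the Satake compactification of $\mathcal A_g$. Then $K_Y-(g-8)\lambda$ is pseudoeffective.*

*Proof.* By the ramification formula, we may assume that $Y$ is birational to $\mathcal A_g$.

We use the following theorem of Tai [Tai]. For $g\ge5$, a modular form of weight $b(g+1)$ vanishing to order at least $b$ at the boundary defines a $b$-canonical form on $Y$.

The product $\chi=\prod_m\theta_m$ is a modular form of weight $w=2^{g-2}(2^g+1)$, vanishing to order $b=2^{2g-5}$ [Mum83]. Apply Tai's theorem to the forms $\chi^qP$, where $q$ is large and divisible and $P$ ranges over the forms of weight $q(b(g+1)-w)$. The forms $P$ have no common zero on the Satake compactification. So $K_Y-(g+1-w/b)\lambda$ is $\mathbb Q$-effective.

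It remains to note that $w/b=8+2^{3-g}\le9$. ∎

Consider first the model of $\mathcal A_g(8,16)$ given by (T1). Here $t=4$, and the class $\frac12\lambda-H$ is $\mathbb Q$-effective on a suitable resolution. By Lemma 5.4, Theorem A (2) applies with $r=2(g-8)$. It gives
$$\operatorname{cov.gon}\mathcal A_g(8,16)\ge4^{(g-8)/3}.$$

Consider next the model $X_{W_2}$ of $\mathcal A_g(2)$. By Proposition 5.3, we may take $t=16$, and the class $128\lambda-H$ is $\mathbb Q$-effective. So Theorem A (2) applies with $r=(g-8)/128$, and
$$\operatorname{cov.gon}\mathcal A_g(2)\ge16^{(g-8)/3840}=2^{(g-8)/960}.$$

For $\ell$ even, there is a finite surjective map $\mathcal A_g(\ell)\to\mathcal A_g(2)$. The gonality of a curve is at least that of any curve it dominates, so the same bound holds for $\mathcal A_g(\ell)$. ∎
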